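\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}
\newcommand{\LL}{\mathcal L}
\newcommand{\qq}{\mathfrak q}
\newcommand{\sumstar}{\sideset{}{^*}\sum}
\newcommand{\sumfam}{\sideset{}{^\flat}\sum}

\begin{document}

\title{The sixth moment of $L'(\rho,\chi)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We obtain an asymptotic formula for the sixth moment of $|L'(\rho,\chi)|$ over the low zeros $\rho$ and the primitive characters $\chi$ of conductor about $Q$. The constant is the one conjectured by Hughes, Keating and O'Connell. For the same family we prove the sixth power cases of Hughes's conjecture on shifted zeros and of Fazzari's weighted density conjecture, the latter with unrestricted Fourier support. We use the Riemann Hypothesis for Dirichlet L-functions, whose proof was recently announced, and no other hypothesis.
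\end{abstract}

\maketitle

\section{Introduction}

We evaluate the sixth moment of the derivative of a Dirichlet L-function at its zeros, on average over characters and conductors, and find the value predicted by random matrix theory. More generally, we determine the density of zeros around the points which dominate the sixth moment of $L(1/2+it,\chi)$.

Gonek and Hejhal conjectured that the mean of $|\zeta'(\rho)|^{2k}$ over the zeros up to height $T$ has order $(\log T)^{k(k+2)}$. Hughes, Keating and O'Connell [HKO] refined this to the asymptotic formula
\begin{equation}\label{hko}
\frac{G(k+2)^2}{G(2k+3)}\,a_k\,(\log T)^{k(k+2)},
\end{equation}
where $G$ is the Barnes function and $a_k$ is the arithmetic factor in the $2k$-th moment of zeta. On the Riemann Hypothesis, the case $k=1$ is a theorem of Gonek [G]. Ng [N] found the order of magnitude for $k=2$. For all positive integers $k$ the order is known from work of Milinovich and Ng [MN] and Kirila [K]. We know of no published asymptotic formula for $k=3$ in any family of L-functions over a number field.

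The continuous sixth moment of Dirichlet L-functions was evaluated by Conrey, Iwaniec and Soundararajan [CIS2] with the asymptotic large sieve [CIS1], which treats polynomials of length up to $Q^{2-\epsilon}$. Summing over zeros multiplies that moment by a sum over primes as large as $Q^3$, well outside this range. Long prime sums also occur in Fazzari's conjecture [F] on the one-level density weighted by $|L|^{2k}$. For the weight $|L|^2$ see [BF], [SS] and [IS]. Bettin and Fazzari [BF] also treat $|\zeta|^4$, with restricted support.

We apply the functional equation in such a way that the primes occur only in the argument of a Kloosterman sum, where their size does no harm. Kuznetsov's formula then leads to automorphic forms of level almost $Q$. The functional equation and the spectral theory of [DI] were combined for the unbalanced terms of the sixth moment by Chandee, Li, Matom\"aki and Radziwi\l\l\ [CLMR]. A similar placing of a long prime sum is used by Xu [X].

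Two remarks concern hypotheses. We use throughout the Riemann Hypothesis for Dirichlet L-functions (GRH). A proof was announced by Alp\"oge, with Claude, in November 2026; see [Ba] and [Li] for written accounts. Readers who prefer may take GRH as an assumption. We assume nothing about the L-functions of the cusp forms that arise. These are controlled by a large sieve for newforms of varying level, which we deduce from Young's large sieve for rationals [Y2].

\section{Statement of results}

Fix a smooth function $W\ge0$, not identically zero and supported in $[1,2]$. A tilde denotes the Mellin transform. Put $\LL=\log Q$ and
$$\sumfam_\chi=\sum_q\frac{W(q/Q)}{\varphi(q)}\sumstar_{\chi\bmod q},$$
where the star restricts to the $\varphi^*(q)$ primitive characters. Let
$$\mathfrak a=\prod_p\Big(1-\frac1p\Big)^{10}\bigg(\sum_{m\ge0}\frac{d_3(p^m)^2}{p^m}+\sum_{j\ge1}\frac{\varphi^*(p^j)}{p^j\varphi(p^j)}\bigg),\qquad
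\mathcal M=\frac{42}{9!}\,\mathfrak a\,\widetilde W(1)\,Q\LL^9 .$$
Here $\mathfrak a\widetilde W(1)Q$ is asymptotically the sum over the family of the usual arithmetic factor for the sixth moment. We write $\rho=1/2+i\gamma$ for the nontrivial zeros of $L(s,\chi)$, counted with multiplicity. In the following theorems $\Phi$ is a fixed continuous function of compact support, and $Q\to\infty$.

\begin{thm}\label{t1}
We have
$$\sumfam_\chi\sum_\gamma\Phi(\gamma)|L'(\rho,\chi)|^6=\Big(\int\Phi+o(1)\Big)\frac{\LL}{2\pi}\cdot\frac{\mathfrak a\,\widetilde W(1)\,Q\LL^{15}}{870912000}.$$
\end{thm}

The zeros have density $\LL/2\pi$, and $G(5)^2/G(9)=1/870912000$. So this is (\ref{hko}) for our family with $k=3$. Next define
$$m(u)=3-9u+12u^3-6u^5,\qquad \mathcal D(x)=1-2\int_0^1m(u)\cos(2\pi ux)\,du .$$

\begin{thm}\label{t2}
For each fixed real $\alpha$,
$$\sumfam_\chi\sum_\gamma\Phi(\gamma)\Big|L\Big(\rho+\frac{2\pi i\alpha}{\LL},\chi\Big)\Big|^6=\Big(\mathcal D(\alpha)\int\Phi+o(1)\Big)\frac{\LL}{2\pi}\mathcal M .$$
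\end{thm}

\begin{thm}\label{t3}
For each continuous function $g$ of rapid decay,
$$\sumfam_\chi\int\Phi(t)|L(\tfrac12+it,\chi)|^6\sum_\gamma g\Big(\frac{(\gamma-t)\LL}{2\pi}\Big)dt=\Big(\int g\mathcal D\int\Phi+o(1)\Big)\mathcal M .$$
\end{thm}

These are the leading terms predicted for $k=3$ by Hughes [H] and Fazzari [F]. The average over conductors is essential to the proofs, which say nothing about $\zeta(s)$ alone.

\section{Basic facts about newforms}

Let $f$ run over the newforms of trivial nebentypus. We include holomorphic and Maass cusp forms, and the Eisenstein series $E_{\psi,\tau}$ with $\psi$ primitive, $\tau$ real and
$$\lambda_f(n)=\sum_{ab=n}\psi(a)\overline\psi(b)(a/b)^{i\tau}.$$
The level of $E_{\psi,\tau}$ is the square of the conductor of $\psi$, and we write $E_\tau=E_{1,\tau}$. Let $N_f$ be the level and $t_f$ the spectral parameter, or the weight if $f$ is holomorphic. Put $\qq_f=N_f(2+|t_f|)^2$. The Satake parameters at $p$ have modulus at most $p^{7/64}$ [KS].

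For cusp forms we have $\sum_{n\le x}\lambda_f(n)^2\ll x\qq_f^\epsilon$ [Iw], and so $L(1+it,f)\ll(\qq_f(1+|t|))^\epsilon$. It also follows that, for fixed $K$,
\begin{equation}\label{rs}
\prod_p\Big(1+K\frac{1+\lambda_f(p)^2}{p^{1+\epsilon}}\Big)\ll\qq_f^\epsilon,\qquad
\prod_{p\le Q}\Big(1+K\frac{1+\lambda_f(p)^2}{p}\Big)\ll\qq_f^\epsilon\LL^{O(1)}.
\end{equation}
For Eisenstein series (\ref{rs}) is clear.

Consider the zeros $\beta+i\gamma$ with $|\gamma|\le C$ of all cuspidal $L(s,f)$ with $\qq_f\le C$. There are absolute constants $c_1,c_2>0$ such that
\begin{equation}\label{zd}
\beta\le1-\frac{c_1}{\log C},\qquad \#\{\text{zeros with }\beta\ge\sigma\}\ll C^{c_2(1-\sigma)}\quad(0\le\sigma\le1).
\end{equation}
The first statement is [IK, Theorem 5.10] together with [HR]. The second is from [TZ].

Call a function on $(0,\infty)$ \emph{admissible} if it and all its derivatives decay rapidly at both ends. Put $\nu(R)=R\prod_{p\mid R}(1+1/p)$. We use Kuznetsov's formula for $\Gamma_0(R)$ at the cusps $\infty$ and $0$ (see [DI] and [KY]), with the spectrum arranged by newforms (see [Y1] for the continuous part). For admissible $\phi_\pm$ and $n\ge1$ it reads
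\begin{equation}\label{kuz}
\sum_\pm\sum_{(d,R)=1}\frac{S(\pm n\overline R,1;d)}{d\sqrt R}\,\phi_\pm\Big(\frac{4\pi\sqrt n}{d\sqrt R}\Big)=\frac1{\nu(R)}\int_{N_f\mid R}\mathcal H(f)\lambda_f(n;R)\,df .
\end{equation}
The measure $df$ does not depend on $R$. It gives a cusp form mass $O(\qq_f^\epsilon)$ [HL]. It is $O(\qq_f^\epsilon)\,d\tau$ on $E_{\psi,\tau}$, and equals $\pi^{-1}|\zeta(1+2i\tau)|^{-2}d\tau$ on $E_\tau$.

The factor $\mathcal H(f)$ is a sum of Bessel transforms of $\phi_\pm$, with signs depending only on $f$. Integration by parts with Bessel's equation bounds it by $(1+|t_f|)^{-A}$ times a seminorm of $\phi_\pm$. Moreover $\mathcal H(E_\tau)$ is continuous in $\tau$, and
\begin{equation}\label{h0}
\mathcal H(E_0)=\int_0^\infty\big(-\pi Y_0(x)\phi_+(x)+2K_0(x)\phi_-(x)\big)\frac{dx}x .
\end{equation}

It remains to describe $\lambda_f(n;R)$. The oldclass of $f$ is spanned by the translates $f_d$, $d\mid R/N_f$, with coefficients $\sqrt d\,\lambda_f(n/d)$. Up to a sign depending only on $f$, the Fricke involution sends $f_d$ to $f_{R/dN_f}$. Hence
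$$\lambda_f(n;R)=\sum_d(\mathcal G^{-1})_{d,R/N_f}\sqrt d\,\lambda_f(n/d),$$
where $\mathcal G$ is the Gram matrix of the $f_d$, scaled to have diagonal $1$. By Rankin--Selberg theory ([ILS, \S2], [Y1]), $\mathcal G$ is a tensor product over primes. Its factor at $p$ is the scaled Gram matrix of the vectors
$$v_i=\big(\lambda_f(p^{k-i})p^{(i-k)/2}\big)_{k\ge0}\in\ell^2,$$
where $\lambda_f$ vanishes at non-integers.

Let $\chi_0$ be the principal character modulo $N_f$. The Hecke relation gives
$$v_0-\lambda_f(p)p^{-1/2}v_1+\chi_0(p)p^{-1}v_2=(1,0,0,\dots).$$
Therefore $\lambda_f(n;R)$ is a product over primes, and the factor with $p^m\|n$ and $p^J\|R/N_f$ is
\begin{equation}\label{old}
\sum_{i=0}^2e_i\,p^{(J-i)/2}\lambda_f(p^{m-J+i}),
\end{equation}
where
$$(e_0,e_1,e_2)=\begin{cases}(1,0,0),&J=0,\\ (1-g_p^2)^{-1}(1,-g_p,0),&J=1,\\ \sigma_p\big(1,-\lambda_f(p)p^{-1/2},\chi_0(p)p^{-1}\big),&J\ge2.\end{cases}$$
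Here $\sigma_p=\|v_0\|^2\ll1$, and $g_p=\lambda_f(p)\sqrt p/(p+\chi_0(p))$ is bounded away from $\pm1$.

\section{The method}

Until the last step of Section 7 we take
\begin{equation}\label{Phi}
\Phi(t)=e^{-t^2+i\omega t}\cosh^2\pi t
\end{equation}
with $\omega$ real and fixed, and we write $\langle F\rangle=\sum^\flat_\chi\int F(t,\chi)\Phi(t)\,dt$. Inside this average, functions of $s$ are evaluated at $1/2+it$.

For $h\in C_c^\infty(\mathbb R)$ put
$$P_h(s,\chi)=\frac1\LL\sum_n\frac{\Lambda(n)\chi(n)}{n^s}\,h\Big(\frac{\log n}\LL\Big).$$
Define $P_h(s)$ and $P_h(s,f)$ in the same way from $\zeta(s)$ and $L(s,f)$. With $\hat h(x)=\int h(u)e(-ux)\,du$ we have, to the right of the zeros and poles,
\begin{equation}\label{logd}
P_h(s,\cdot)=-\frac1\LL\int\hat h(x)\frac{L'}L\Big(s-\frac{2\pi ix}\LL,\cdot\Big)dx .
\end{equation}
Let $D_g(t,\chi)=\sum_\gamma g((\gamma-t)\LL/2\pi)$. If $\hat g\in C_c^\infty(\mathbb R)$, the explicit formula gives
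\begin{equation}\label{expl}
D_g=\hat g(0)-P_{\hat g}-\overline{P_{\widehat{\overline g}}}+O\big(\LL^{-1}\log(2+|t|)\big).
\end{equation}
Our task is thus to evaluate $\langle|L|^6P_h\rangle$ with no restriction on the support of $h$. We fix $h$ and write $P=P_h$.

The functional equation is $L(1-s,\overline\chi)=Y(s,\chi)L(s,\chi)$, where
$$Y(s,\chi)^2=\tau(\overline\chi)^2q^{2s-2}\big(\Gamma_+(s)+\chi(-1)\Gamma_-(s)\big),$$
$$\Gamma_-(s)=2(2\pi)^{-2s}\Gamma(s)^2,\qquad\Gamma_+(s)=\Gamma_-(s)\cos\pi s .$$
Fix $0<\delta<1/100$ and put $B=Q^{1-\delta}$. Let $V$ be smooth, equal to $1$ on $[0,1]$ and zero beyond $2$. The approximate functional equation [IK, \S5.2] gives, for $s=1/2+it$,
$$L(1-s,\overline\chi)=H(s,\chi)+Y(s,\chi)S(t,\chi),$$
$$H=\sum_bV(b/B)\overline\chi(b)b^{s-1},\qquad S=\sum_nV_t(nB/q)\chi(n)n^{-s}.$$
Here $V_t(y)\ll_A(1+y/(1+|t|))^{-A}$, and $V_t$ depends on $\chi$ only through its parity. Hence
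\begin{equation}\label{split}
|L|^6=Y^2L^5H+O(|L|^5|S|).
\end{equation}
The polynomial $S$ is very short, and H\"older's inequality will dispose of it. So we study
$$T(\theta)=\langle Y^2L^5e^{\theta P}H\rangle\qquad(|\theta|\le1),$$
of which we need only $T(0)$ and $T'(0)$. The exponential makes the coefficients multiplicative: we have $\zeta(s)^5e^{\theta P(s)}=\sum a(n)n^{-s}$ with $|a(n)|\le d_K(n)$ for some $K=K(h)$.

Let $\kappa_r(n)=c_r(n)/\varphi(r)$, where $c_r$ is the Ramanujan sum. For every integer $n$,
\begin{equation}\label{gauss}
\frac1{\varphi(q)}\sumstar_{\chi\bmod q}\tau(\overline\chi)^2\chi(n)=\sum_{\substack{dr=q\\(d,r)=1}}\mu^2(r)\kappa_r(n)S(n\overline r^2,1;d).
\end{equation}
Indeed, both sides have the same twisted multiplicativity, so it suffices to take $q=p^j$. If $p\nmid n$, the average over all characters is $S(n,1;q)$. The imprimitive ones contribute $1/(p-1)$ when $j=1$ and nothing otherwise. If $p\mid n$, both sides vanish.

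We move the $t$-integral in $T$ to $\Re s=2$, expand, and apply (\ref{gauss}). With $q=dr$ and $R=br^2$ we get
\begin{equation}\label{T}
T=\sum_\pm\sum_{b,r,d}\sum_n\frac{V(b/B)W(q/Q)}{bq^2}\,\mu^2(r)\kappa_r(n)a(n)S(\pm n\overline R,1;d)\,\Omega_\pm\Big(\frac n{bq^2}\Big).
\end{equation}
Here $b,r,d$ are pairwise coprime and
$$\Omega_\pm(y)=\int\Phi(t)\Gamma_\pm(\tfrac12+it)y^{-1/2-it}dt .$$
The factor $\cosh^2\pi t$ cancels the poles of $\Gamma_\pm$, so $\Omega_\pm$ is admissible.

Let $T_\infty$ be the part of (\ref{T}) with $r>Q^{\delta/4}$. In the rest we insert
$$\frac{W(q/Q)}q=\frac1{\pi i}\int_{(2)}\widetilde W(2v-1)Q^{2v-1}q^{-2v}dv$$
and apply (\ref{kuz}) with $\phi_\pm(4\pi\sqrt y)=y^v\Omega_\pm(y)$. Call the resulting transform $\mathcal H_v(f)$, and put $\widetilde U_f(v)=2\widetilde W(2v-1)\mathcal H_v(f)$. This is entire, and in vertical strips
\begin{equation}\label{decay}
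\widetilde U_f(v)\ll_A(1+|v|)^{-A}(1+|t_f|)^{-A}.
\end{equation}
All sums and integrals converge absolutely, and we obtain
\begin{equation}\label{spec}
T=T_\infty+\int T_f\,df,\qquad T_f=\frac1{2\pi i}\int_{(2)}\widetilde U_f(v)Q^{2v-1}Z_f(v)\,dv,
\end{equation}
$$Z_f(v)=\sum_{\substack{(b,r)=1,\ r\le Q^{\delta/4}\\N_f\mid R}}\frac{V(b/B)\mu^2(r)b^{v-1/2}}{\nu(R)}\sum_n\frac{\kappa_r(n)a(n)\lambda_f(n;R)}{n^v}.$$
Only levels $N_f\le R\le2Q^{1-\delta/2}$ occur.

\section{A large sieve for newforms}

Nearly $Q^2$ cusp forms appear in (\ref{spec}). To estimate their contribution we need a large sieve of the best possible strength in the level.

\begin{thm}\label{ls}
For $N,X,\Theta\ge1$ and any complex numbers $\alpha_n$,
$$\sum_{\substack{f\ \mathrm{cuspidal}\\N_f\le N,\ |t_f|\le\Theta}}\Big|\sum_{n\le X}\alpha_n\lambda_f(n)\Big|^2\ll_\epsilon\Theta^5(NX)^\epsilon(N^2+X)\sum_{n\le X}|\alpha_n|^2 .$$
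\end{thm}

The proof is given in Section 8.

\section{Two propositions}

Let $M(\theta)$ be the contribution of the series $E_\tau$ to (\ref{spec}), and put $E(\theta)=T(\theta)-M(\theta)$.

\subsection{Evaluation of $M(\theta)$}

Take $f=E_\tau$ and $v=1+s$ with $\Re s=1/\LL$. Write
$$V(b/B)=\frac1{2\pi i}\int_{(2/\LL)}\widetilde V(z_3)(B/b)^{z_3}dz_3,$$
and put $z_1=s+i\tau$, $z_2=s-i\tau$. Without the bound on $r$, the sum over $b,r,n$ is an Euler product. By (\ref{old}) its factor at $p$ is made up as follows.

The terms with $p\nmid br$ give
$$1+a(p)(p^{-1-z_1}+p^{-1-z_2})+O(p^{-2}).$$
The terms with $p\|b$ give
$$a(p)p^{-1-z_3}-p^{-1-z_3+z_1}-p^{-1-z_3+z_2}+O(p^{-2}).$$
The terms with $p^2\mid b$ give $O(p^{-2})$, and those with $p\mid r$ give $O(p^{-3})$.

These estimates hold for the sums of absolute values, so removing the bound on $r$ costs $O(Q^{1-\delta/4})$. Since $(2\pi i)^{-1}ds\,d\tau=\pi(2\pi i)^{-2}dz_1dz_2$, up to this error $M(\theta)$ equals
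\begin{equation}\label{M}
\frac Q{(2\pi i)^3}\iiint\frac{\widetilde U_{E_\tau}(1+s)\widetilde V(z_3)\mathcal A(z)\,Q^{z_1+z_2}B^{z_3}\prod_{j=1}^3\zeta(1+z_j)^5e^{\theta P(1+z_j)}}{|\zeta(1+z_1-z_2)|^2\,\zeta(1+z_3-z_1)\,\zeta(1+z_3-z_2)}\,dz,
\end{equation}
where $\mathcal A(z)=\prod_p(1+O(p^{-2}))$ uniformly.

Replace each $z_j$ by $z_j/\LL$ and let $Q\to\infty$. By Mertens' theorem $P(1+z/\LL)$ is bounded and tends to
$$\check h(z)=\int_0^\infty h(u)e^{-zu}du.$$
For $\Re z\ge0$ we have $\zeta(1+z)\ll(1+|z|)^2/|z|$ and $1/\zeta(1+z)\ll|z|$. Also $z\widetilde V(z)$ decays rapidly and equals $1$ at $z=0$. With (\ref{decay}) these facts bound the rescaled integrand, Jacobian included, by a constant times
$$\LL^9\,\frac{|z_1-z_2|^2|z_3-z_1||z_3-z_2|}{|z_1z_2|^5|z_3|^6}\ll\frac{\LL^9}{|z_1z_2z_3|^2}.$$
So dominated convergence applies, and two constants remain to be found.

The functions $-2\pi Y_0(4\pi\sqrt y)$ and $4K_0(4\pi\sqrt y)$ have Mellin transforms $\Gamma_+$ and $\Gamma_-$. Also $\sum_\pm\Gamma_\pm(s)\Gamma_\pm(1-s)=1$. Hence (\ref{h0}) gives $\mathcal H_1(E_0)=\frac14\int\Phi$, and so
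$$\widetilde U_{E_0}(1)=\tfrac12\widetilde W(1)\int\Phi .$$

For fixed $p$ and $m$ we have $a(p^m)\to d_5(p^m)$. Thus the limit of $\mathcal A$ is found by putting $a=d_5$, $z=0$ and $\lambda_f(p^m)=m+1$. Let $x=1/p$ and $y=x/(1-x)$. Then $g_p=2\sqrt x/(1+x)$, $\sigma_p=(1+x)(1-x)^{-3}$, and
$$(1-x)^5\sum_md_5(p^m)x^m\,(1,\,m,\,m^2)=(1,\ 5y,\ 5y+30y^2).$$
The terms with $p\nmid br$, with $p\|b$ and with $p^2\mid b$ give $(1-x)^{-5}$ times
$$1+5y,\qquad 3y(1+y),\qquad 6y^2(1+y)$$
respectively. The terms with $p\mid r$ give
$$(1-x)^{-5}y(3y-1)+x(1-x-x^2)(1-x)^{-4}.$$
The total is
$$(1-x)^{-3}\bigg(\frac{1+4x+x^2}{(1-x)^5}+\frac{x(1-x-x^2)}{1-x}\bigg),$$
and the two fractions are the two series in the definition of $\mathfrak a$. Removing the zeta factors multiplies this by $(1-x)^{13}$. Therefore $\mathcal A\to\mathfrak a$.

We have shown that $M(\theta)/Q\LL^9$ converges boundedly for $|\theta|\le1$ to $\mathfrak a\widetilde W(1)I_\delta(\theta)\int\Phi$, where
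$$I_\delta(\theta)=-\frac1{2(2\pi i)^3}\iiint(z_1-z_2)^2(z_3-z_1)(z_3-z_2)\,z_1z_2\,e^{-\delta z_3}\prod_{j=1}^3\frac{e^{z_j+\theta\check h(z_j)}}{z_j^6}\,dz .$$
By Cauchy's formula the derivatives at $\theta=0$ converge too. In the same way $I_\delta^{(e)}(0)\to I_0^{(e)}(0)$ as $\delta\to0$, for $e=0,1$.

In $I_0$ we take all three lines to be $\Re z_j=1$ and symmetrize. The polynomial factor becomes $\frac13\prod_{i<j}(z_i-z_j)^2$, so
$$I_0(\theta)=-\det\big(\mu_{i+j}(\theta)\big)_{0\le i,j\le2},\qquad\mu_l(\theta)=\frac1{2\pi i}\int_{(1)}e^{z+\theta\check h(z)}z^{l-6}dz .$$
We have
$$\mu_l(0)=\frac1{(5-l)!},\qquad\mu_l'(0)=\int_0^1h(u)\frac{(1-u)^{5-l}}{(5-l)!}\,du .$$
The matrix $(\mu_{i+j}(0))$ has determinant $-1/8640=-42/9!$ and inverse
$$\begin{pmatrix}720&-360&60\\-360&168&-24\\60&-24&3\end{pmatrix}.$$
Hence $I_0'(0)/I_0(0)$ is the integral of $h(u)$ over $[0,1]$ against
$$6(1-u)^5-30(1-u)^4+48(1-u)^3-24(1-u)^2+3(1-u)=m(u).$$
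This proves

\begin{proposition}\label{pA}
For $e=0,1$ we have $M^{(e)}(0)=(J_e(\delta)\int\Phi+o(1))\mathcal M$ as $Q\to\infty$. As $\delta\to0$ we have $J_0(\delta)\to1$ and $J_1(\delta)\to\int_0^1h(u)m(u)\,du$.
\end{proposition}

\subsection{Estimation of $E(\theta)$}

By GRH and (\ref{logd}), for non-principal $\chi$ of modulus at most $2Q$,
\begin{equation}\label{lind}
L(s,\chi)^5e^{\theta P(s,\chi)}\ll(Q(1+|s|))^\epsilon\qquad(\Re s\ge\tfrac12+\epsilon).
\end{equation}

We begin with $T_\infty$. With $G_\chi(n)=\sum_{x\bmod d}\chi(x)e(nx/d)$ we have
$$S(\pm n\overline R,1;d)=\frac1{\varphi(d)}\sum_{\chi\bmod d}\chi(R)\tau(\chi)G_\chi(\pm n).$$
For the principal character $|\tau(\chi)|\le1$ and $|G_\chi(n)\kappa_r(n)|\le(n,dr)/\varphi(r)$. Estimating trivially, it contributes $O(BQ^\epsilon)$ to $T_\infty$.

If $\chi$ is induced by a primitive character $\chi^*$ modulo $d^*>1$, then
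$$G_\chi(n)=\tau(\chi^*)\sum_{k\mid(n,d/d^*)}k\,(\mu\chi^*)(d/d^*k)\,\overline{\chi^*}(n/k).$$
Hence $\sum_na(n)\kappa_r(n)G_\chi(n)n^{-s}$ is $\tau(\chi^*)$ times the function (\ref{lind}) for $\overline{\chi^*}$, times a finite Euler product. On $\Re s=1/2+\epsilon$ that product is $\ll(d/d^*)^{1/2}Q^\epsilon$. On the same line GRH gives
$$\sum_{(b,r)=1}V(b/B)\chi(b)b^{s-1}\ll(Q(1+|s|))^{2\epsilon}.$$
We open $\Omega_\pm$ on this line. The non-principal characters contribute
$$\ll Q^{\epsilon-1}\sum_{r>Q^{\delta/4}}\ \sum_{d\le2Q/r}d\ll Q^{1-\delta/4+\epsilon}.$$
Thus $T_\infty\ll Q^{1-\delta/4+\epsilon}$ for $|\theta|\le1$, and the same bound holds for $T_\infty'(0)$.

Next we factor $Z_f$. For a series $G(v)=\sum w(\xi)\xi^v$ over positive rationals $\xi$, put $\|G\|_\sigma=\sum|w(\xi)|\xi^\sigma$. This norm is submultiplicative.

\begin{lem}\label{fac}
We have $Z_f(v)=L(v,f)^5e^{\theta P(v,f)}G_f(v)$, where $G_f$ is such a series. It is supported on $\xi\le2B$, and
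$$\|G_f\|_\sigma\ll\qq_f^\epsilon\LL^{O(1)}N_f^{\sigma-3/2}\qquad(\tfrac12+\epsilon\le\sigma\le1).$$
The same bound holds for $G_f'=\partial G_f/\partial\theta$ at $\theta=0$.
\end{lem}

\begin{proof}
The Euler factor of $L(v,f)^{-5}e^{-\theta P(v,f)}$ has bounded norm. It is $1-a(p)\lambda_f(p)p^{-v}$ plus a series of norm $O((1+\lambda_f(p)^2)p^{-2\sigma})$. Fix $b$ and $r$, and multiply this factor by the Euler factor of the sum over $n$ in $Z_f$.

If $p\nmid R$, the product has norm $1+O((1+\lambda_f(p)^2)p^{-2\sigma})$. If $p\mid R$ and $p^J\|R/N_f$, then by (\ref{old}) it has norm
$$\ll(J+1)^{O(1)}(1+|\lambda_f(p)|)p^{J(1/2-\sigma)}.$$
Also $b^{\sigma-1/2}/\nu(R)\le R^{\sigma-3/2}$. By (\ref{rs}), the pair $b,r$ therefore contributes
$$\ll\qq_f^\epsilon N_f^{\sigma-3/2}\prod_{\substack{p^J\|R/N_f\\J\ge1}}(J+1)^{O(1)}(1+|\lambda_f(p)|)p^{-J}.$$
Each $R\le Q$ arises from at most $2^{\#\{p\mid R\}}$ pairs. Summing with (\ref{rs}) gives the bound for $G_f$, and Cauchy's formula gives it for $G_f'$.
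\end{proof}

For $f=E_{\psi,\tau}$ with $\psi\ne1$ we move to $\Re v=1/2+\epsilon$ and use (\ref{lind}). There are at most $k$ characters $\psi$ with $N_f=k^2$, so these series contribute $\ll Q^\epsilon\sum_{k\le Q}k^{-1}\ll Q^{2\epsilon}$.

It remains to treat cusp forms. By Lemma \ref{fac}, each of $T_f(0)$ and $T_f'(0)$ is a sum of at most two integrals
\begin{equation}\label{Tf}
\frac1{2\pi i}\int\widetilde U_f(v)Q^{2v-1}L(v,f)^5P(v,f)^eG(v)\,dv,
\end{equation}
with $e\in\{0,1\}$ and $G\in\{G_f,G_f'\}$. Let $\eta>0$ be a small absolute constant.

\medskip\noindent\emph{Levels $N_f\le Q^\eta$.} Write $h=h_1+h_2$ smoothly, with $h_1$ supported in $u\le1$ and $h_2$ in $u\ge1/2$. If $e=0$, or if $P=P_{h_1}$, we move to $\Re v=3/4$. There $P_{h_1}\ll Q^{1/4+7/64}$. By the convexity bound, these terms total $O(Q^{7/8+O(\eta)})$.

For $P_{h_2}$ we use the line $\Re v=1$. The explicit formula gives
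$$P_{h_2}(1+it,f)=-\sum_{\beta+i\gamma}\int h_2(u)Q^{u(\beta+i\gamma-1-it)}du,$$
where the sum is over all zeros of $L(s,f)$. Each term is
$$\ll Q^{(\beta-1)/2}(1+|\beta+i\gamma-1-it|)^{-A}.$$
Zeros with $\beta\le1/2$ contribute $O(Q^{3/4+O(\eta)})$ in all. The other zeros contribute
$$\ll Q\LL^{O(1)}\sum_{N_f\le Q^\eta}N_f^{-1/4}(1+|t_f|)^{-A}\sum_{\beta>1/2}Q^{(\beta-1)/2}(1+|\gamma|)^{-A}.$$
We group the terms dyadically by $\qq_f(1+|\gamma|)\asymp C$. Those with $C>Q^{2\eta}$ are negligible when $A$ is large. For the rest $C^{c_2}\le Q^{1/4}$, and (\ref{zd}) bounds each group by
$$\ll\LL\,C^{-1/4}\exp\Big(-\frac{c_1\LL}{4\log C}\Big).$$
So the small levels contribute $O(Q\exp(-c\sqrt\LL))$ for some $c>0$.

\medskip\noindent\emph{Levels $N_f\asymp N$ with $Q^\eta\le N\le2Q^{1-\delta/2}$.} Let $b_f(n)$ be the coefficients of $L(v,f)^5P(v,f)^e$, and let $U_f$ be the inverse Mellin transform of $\widetilde U_f$. Then (\ref{Tf}) equals
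$$\frac1Q\sum_\xi w(\xi)\sum_nb_f(n)U_f\Big(\frac n{\xi Q^2}\Big).$$
The terms with $\xi Q^2<Q^{-\epsilon}$ are negligible. We claim that for $Q^{-\epsilon}\le X\le Q^3$,
\begin{equation}\label{mean}
\sum_{N_f\asymp N}\ \sup_{X\le x\le2X}\Big|\sum_nb_f(n)U_f(n/x)\Big|\ll Q^\epsilon\big(N^2X^{1/2}+N^{5/4}X^{3/4}+X\big).
\end{equation}

To prove this, express $P$ through $L'/L$ by (\ref{logd}). Let $F$ be the part of the Dirichlet series $1/L(v,f)$ with $n\le Q^\eta$, and let $k=\lceil4/\eta\rceil$. Heath-Brown's identity [HB],
$$\frac{L'}L=\sum_{j=1}^k(-1)^{j-1}\binom kjL'L^{j-1}F^j,$$
holds for the coefficients with $n\le Q^4$. Split every factor smoothly into dyadic pieces and discard the products longer than $XQ^\epsilon$. Then separate the variables by Mellin inversion on $\Re v=0$. Now $x$ occurs only in a factor of modulus $1$.

By rapid decay we may suppose that $t_f$ and all variables of integration are $O(Q^{\epsilon/10})$. The functional equation then shows that a piece of $L$ or $L'$ longer than $NQ^\epsilon$ is negligible. Since $Q^\eta\le N$, every remaining piece has length at most $NQ^\epsilon$. Assigning each piece in turn to the shorter of two products, we obtain lengths $X_1,X_2$ with
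$$X_1X_2\ll XQ^\epsilon,\qquad X_1\le X_2\ll(XN)^{1/2}Q^\epsilon .$$

By the Hecke relations each product has the form
$$\sum_{(d,N_f)=1}\ \sum_{n\ll X_i/d^2}\alpha_d(n)\lambda_f(n),$$
where $\alpha_d(n)\ll Q^\epsilon$ does not depend on $f$. By Minkowski's inequality and Theorem \ref{ls}, its squared modulus summed over $f$ is $\ll Q^\epsilon(N^2+X_i)X_i$. Cauchy's inequality now gives (\ref{mean}).

By Lemma \ref{fac},
$$\sum_{X\le\xi Q^2\le2X}|w(\xi)|\ll Q^\epsilon N^{\sigma-3/2}(Q^2/X)^\sigma .$$
We use this with $\sigma=1/2+\epsilon$, $3/4$ and $1$ for the three terms of (\ref{mean}). The levels $N_f\asymp N$ then contribute
$$\ll Q^\epsilon\big(N+(NQ)^{1/2}+QN^{-1/2}\big)\ll Q^{1-\delta/4+\epsilon}+Q^{1-\eta/2+\epsilon}.$$
Collecting these estimates, we arrive at

\begin{proposition}\label{pB}
For fixed $\delta$ and $h$, both $E(0)$ and $E'(0)$ are $O(Q)$.
\end{proposition}

\section{Proof of the theorems}

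We shall need majorants of small Fourier support. Fix a Schwartz function $k_0\ge0$ with $k_0\ge1$ on $[0,1]$ and $\hat k_0$ supported in $[-1/10,1/10]$. For $g$ of rapid decay put
$$g^+(x)=\sum_{n\in\mathbb Z}k_0(x-n)\max_{[n,n+1]}|g| .$$
Then $g^+\ge|g|$, and $g^+$ is a Schwartz function whose Fourier transform is supported in $[-1/10,1/10]$.

\begin{lem}\label{short}
If $\omega=0$ and $Q$ is large in terms of $\delta$, then
$$\langle|S|^6(1+|P_h|)^6\rangle\ll\delta^9\mathcal M,$$
with a constant independent of $\delta$.
\end{lem}

\begin{proof}
We may discard $|t|>\LL$, and the terms of $S$ with $n>y=Q^{2\delta}$. Write $h=h_1+\hat g$, where $h_1$ is supported in $u\le1/10$ and $\hat g$ in $u>0$. Two applications of (\ref{expl}) give
$$|P_{\hat g}|\le D_{g^+}+O(1)\ll1+|P_{\widehat{g^+}}|.$$
So we may suppose that $h$ is supported in $u\le1/10$.

Split $P_h=P_1+P_2$, where $P_1$ contains the powers of the primes up to $y$. The polynomials $S$ and $SP_1$ have bounded coefficients, since $1*\Lambda=\log$, and they are supported on $y$-smooth integers. The coefficients $c(n)$ of $P_2^3$ are bounded and satisfy $\sum|c(n)|/n\ll1$. They are supported on integers free of primes up to $y$.

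The cubes of $S$, $SP_1$ and $SP_2$ are shorter than $Q$. By orthogonality, the mean square of each over all $\chi\bmod q$ is
$$\ll\prod_{p\le y}\sum_md_3(p^m)^2p^{-m}\ll(\delta\LL)^9 .$$
We apply this with the weight $V_t$ of each parity and sum over $q$.
\end{proof}

By (\ref{split}), Lemma \ref{short} and H\"older's inequality,
$$\langle|L|^6P_h^e\rangle=T^{(e)}(0)+O\big(\delta^{3/2}\mathcal M^{1/6}\mathcal M_0^{5/6}\big)\qquad(e=0,1),$$
where $\mathcal M_0$ denotes $\langle|L|^6\rangle$ for $\omega=0$. The case $e=\omega=0$ and the two propositions show that $\mathcal M_0\ll\mathcal M$. Letting $Q\to\infty$ and then $\delta\to0$, we obtain
$$\frac{\langle|L|^6\rangle}{\mathcal M}\to\int\Phi,\qquad\frac{\langle|L|^6P_h\rangle}{\mathcal M}\to\int\Phi\int_0^1h(u)m(u)\,du .$$
The second limit for $\overline\Phi$ gives, on conjugating, the limit with $\overline{P_h}$ in place of $P_h$. So by (\ref{expl}), whenever $\hat g\in C_c^\infty(\mathbb R)$,
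\begin{equation}\label{dens}
\frac{\langle|L|^6D_g\rangle}{\mathcal M}\to\Big(\hat g(0)-\int_{-1}^1\hat g(u)m(|u|)\,du\Big)\int\Phi=\int g\mathcal D\int\Phi .
\end{equation}

We now pass to values at the zeros. The function
$$F(t)=\Phi(t)L(\tfrac12+it,\chi)^3L(\tfrac12-it,\overline\chi)^3$$
is entire, and $F(t\pm iA)\ll_AQ^{3A}e^{-t^2/2}$ for $A\ge1$. Write $F(t)=\int F^*(u)Q^{iut}du$. Shifting contours shows that $F^*$ and its first two derivatives are $\ll_A\LL^3Q^{-A(|u|-3)}$.

Let $k(u)$ be either $(iu)^6$ or $e(\alpha u)$, and choose $\hat g\in C_c^\infty(\mathbb R)$ equal to $k$ on $[-4,4]$. Integrating by parts twice in the range $|u|\ge4$, we find
$$\int F^*(u)k(u)Q^{iu\gamma}du=\frac\LL{2\pi}\int F(t)\,g\Big(\frac{(\gamma-t)\LL}{2\pi}\Big)dt+O\Big(\frac{Q^{-2}}{1+\gamma^2}\Big).$$
We sum this over $\gamma$ and $\chi$ and apply (\ref{dens}).

For $k(u)=(iu)^6$ the left side is
$$\LL^{-6}F^{(6)}(\gamma)=720\,\LL^{-6}\Phi(\gamma)|L'(\rho,\chi)|^6,$$
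whether or not the zero is simple. Also
$$\int g\mathcal D=2\int_0^1u^6m(u)\,du=\frac1{140}.$$
Since $720\cdot140\cdot8640=870912000$, this is Theorem \ref{t1} for the weights (\ref{Phi}).

For $k(u)=e(\alpha u)$ the left side is $F(\gamma+2\pi\alpha/\LL)$, and $\int g\mathcal D=\mathcal D(\alpha)$. This is Theorem \ref{t2} for the same weights, with the argument of $\Phi$ shifted by $o(1)$.

Finally we remove the restriction (\ref{Phi}). In each of these two cases, and in (\ref{dens}) when $g\ge0$, the normalized sum is $\int\Phi\,d\mu_Q$ for a positive measure $\mu_Q$. We have shown that the Fourier transform of $e^{-t^2}\cosh^2(\pi t)\,d\mu_Q$ converges at every $\omega$ to that of the stated multiple of $e^{-t^2}\cosh^2(\pi t)\,dt$. By L\'evy's continuity theorem the measures converge weakly, and a shift by $o(1)$ does not change the limit. This proves Theorems \ref{t1} and \ref{t2}.

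A real $g$ with $\hat g\in C_c^\infty(\mathbb R)$ is the difference of the non-negative functions $g^+$ and $g^+-g$. So Theorem \ref{t3} holds whenever $\hat g\in C_c^\infty(\mathbb R)$. For general $g$, convolution with an approximate identity gives $g_1$ with $\hat g_1\in C_c^\infty(\mathbb R)$ and $\int(g-g_1)^+$ as small as we please. Applying the known case to $g_1$, and to $(g-g_1)^+$ with the weight $|\Phi|$, completes the proof.

\section{The large sieve revisited}

We now prove Theorem \ref{ls}. The input is Young's large sieve for rationals ordered by height [Y2], whose proof uses the divisor switching of the asymptotic large sieve. It states that
\begin{equation}\label{young}
\sum_{k\le N}\ \sumstar_{\chi\bmod k}\Big|\sum_{\substack{cd\le X\\(c,d)=1}}\alpha_{c,d}\chi(d)\overline\chi(c)\Big|^2\ll(NX)^\epsilon(N^2+X)\sum|\alpha_{c,d}|^2,
\end{equation}
where $c,d$ are positive integers. We first recast it on the projective line.

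Call a function on $\mathbb P^1(\mathbb Z/q)$ \emph{new} if, for each $p\mid q$, it sums to zero on every fibre of the map to $\mathbb P^1(\mathbb Z/(q/p))$. Let $\mathcal V$ be the set of points $(c:d)\in\mathbb P^1(\mathbb Q)$ with $c,d$ coprime and $|cd|\le X$.

\begin{lem}\label{proj}
If $F_q$ is a new function on $\mathbb P^1(\mathbb Z/q)$ for each $q\le N$, then
$$\sum_{x\in\mathcal V}\Big|\sum_{q\le N}F_q(x)\Big|^2\ll(NX)^\epsilon(N^2+X)\sum_{q\le N}\frac1{\nu(q)}\sum_{x\in\mathbb P^1(\mathbb Z/q)}|F_q(x)|^2 .$$
\end{lem}

\begin{proof}
Given $\alpha$ on $\mathcal V$, let $\Pi_q\alpha$ be the orthogonal projection onto the new functions of its push-forward to $\mathbb P^1(\mathbb Z/q)$. By duality we must show that
$$\sum_{q\le N}\nu(q)\|\Pi_q\alpha\|^2\ll(NX)^\epsilon(N^2+X)\|\alpha\|^2 .$$
The two points with $cd=0$ contribute $O(N^2\|\alpha\|^2)$. By symmetry we may then assume $c,d>0$. Put
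$$A(r,s,\chi)=\sum_{r\mid c,\ s\mid d}\alpha_{c,d}\,\chi(d/s)\overline\chi(c/r).$$
We claim that
\begin{equation}\label{loc}
\nu(q)\|\Pi_q\alpha\|^2\ll q^\epsilon\sum_{rskm=q}rs\,\frac{(m,rs)}m\sumstar_{\chi\bmod k}|A(r,s,\chi)|^2 .
\end{equation}
Inequalities between non-negative Hermitian forms pass to tensor products. So it suffices to prove this for $q=p^j$ with an absolute constant.

Let $j=1$. The norm of $\Pi_p\alpha$ is at most the distance from the push-forward to any constant. We take the constant to be its mean on the points with $p\nmid cd$. This bounds the left side of (\ref{loc}) by a multiple of
$$\sumstar_{\chi\bmod p}|A(1,1,\chi)|^2+p|A(p,1,1)|^2+p|A(1,p,1)|^2+p^{-1}|A(1,1,1)|^2,$$
as required.

Let $j\ge2$. Divide the line into strata according to $r=(c,q)$ and $s=(d,q)$. The ratio of $d/s$ to $c/r$ identifies a stratum with the units modulo $q/rs$. If $p^2\mid q/rs$, the stratum is a union of fibres, and a new function restricts to a combination of primitive characters. By Parseval's identity these strata give terms of (\ref{loc}) with $m=1$. So do the strata with $rs=q$, and the primitive characters on the strata with $rs=q/p$. The principal character on a stratum with $rs=q/p$ gives $A(q/p,1,1)-A(q,1,1)$, or its mirror image, with weight $O(q/p)$. This is covered by the terms with $k=1$, and (\ref{loc}) follows.

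Now sum (\ref{loc}) over $q\le N$. We have $\sum_{m\le N}(m,rs)/m\ll N^\epsilon$. For fixed $r,s$ we apply (\ref{young}) with $N/rs$ and $X/rs$ in place of $N$ and $X$. This gives
$$\ll(NX)^\epsilon(N^2+X)\sum_{r\mid c,\ s\mid d}|\alpha_{c,d}|^2 .$$
Summing over $r,s$ with the divisor bound proves the lemma.
\end{proof}

To pass to cusp forms we choose vectors through the Kirillov model, as in [BH]. Let $\Gamma=SL_2(\mathbb Z)$, and use the Iwasawa coordinates $x,y,\vartheta$ on $SL_2(\mathbb R)$. Fix a non-zero smooth function $K$ supported in $[1,2]$. The automorphic representation generated by a cuspidal newform $f$ contains a smooth vector $\phi_f$ on $\Gamma_0(N_f)\backslash SL_2(\mathbb R)$, new at every prime, with
$$\phi_f(x,y,0)=\sum_{n\ge1}\frac{\lambda_f(n)}{\sqrt n}K(ny)e(nx).$$
We take norms with respect to the invariant probability measure. The Rankin--Selberg formula gives $\|\phi_f\|\ll\qq_f^\epsilon$. The action of the Lie algebra in the Kirillov model gives $\|\partial_\vartheta\phi_f\|\ll(1+|t_f|)^2\|\phi_f\|$; see [BH, \S2].

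Given complex numbers $\beta_f$, put
$$\Psi_q=\sum_{\substack{N_f=q\\|t_f|\le\Theta}}\beta_f\phi_f,\qquad\Psi=\sum_{q\le N}\Psi_q .$$
By Parseval's identity in $x$ and Sobolev's inequality in $\vartheta$,
$$\sum_{X\le n\le2X}\Big|\sum_f\beta_f\lambda_f(n)\Big|^2\ll\int_0^{2\pi}\!\!\int_{1/2X}^{2/X}\!\int_0^1\big(|\Psi|^2+|\partial_\vartheta\Psi|^2\big)\frac{dx\,dy}{y^2}\,d\vartheta .$$
We fold the region of integration into the standard fundamental domain for $\Gamma$. The term with $|\Psi|^2$ is then
$$\ll\int_{\Gamma\backslash SL_2(\mathbb R)}\ \sum_{\substack{\sigma\in\Gamma_\infty\backslash\Gamma\\ \Im(\sigma gi)\ge1/2X}}\Big|\sum_{q\le N}\Psi_q(\sigma g)\Big|^2dg .$$
Let $z=gi$, and let $(c,d)$ be the bottom row of $\sigma$. Then $|cz+d|^2\le2X\Im z$. Since $z$ lies in the fundamental domain, this forces $cd\ll X$.

For fixed $g$, the function $\sigma\mapsto\Psi_q(\sigma g)$ is defined on $\Gamma_0(q)\backslash\Gamma=\mathbb P^1(\mathbb Z/q)$. It is new, because the trace of $\Psi_q$ to each level $q/p$ vanishes. We apply Lemma \ref{proj} for each $g$ and integrate. The last display is then
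$$\ll(NX)^\epsilon(N^2+X)\sum_{q\le N}\|\Psi_q\|^2 .$$
The same argument applies to $\partial_\vartheta\Psi$. Distinct newforms generate orthogonal representations, so
$$\sum_{X\le n\le2X}\Big|\sum_f\beta_f\lambda_f(n)\Big|^2\ll\Theta^5(NX)^\epsilon(N^2+X)\sum_f|\beta_f|^2 .$$
Dyadic summation and duality give Theorem \ref{ls}.

\end{document}
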